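# Nonnegatively Curved Spaces Are Euclidean up to Polynomial Distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-dimensional Alexandrov space of nonnegative curvature embeds into Euclidean space of dimension $O(n^2\log^2 n)$ with distortion $O(n\sqrt{\log n})$. Zolotov showed that both quantities are bounded by some function of $n$, and flat tori show that the distortion can be $\Omega(\sqrt n)$. We also obtain polynomial bounds for bounded subsets of spaces of curvature at least $-1$. The proof adapts the gluing method that Makarychev and Makarychev used for unions of Euclidean metric spaces. Several open problems conclude the paper.

## 1. Introduction

This paper answers the following question, the quantitative form of a conjecture of Eriksson-Bique [E].

**Question 1.** *Let $M$ be an $n$-dimensional Alexandrov space of nonnegative curvature. Does $M$ embed into Euclidean space with distortion polynomial in $n$? Can the dimension of the Euclidean space be polynomial as well?*

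Both answers are positive: distortion $O(n\sqrt{\log n})$ and dimension $O(n^2\log^2n)$ suffice. No assumption on volume, diameter or smoothness is needed.

The question has been studied most closely for flat tori. Khot and Naor [KN] found $n$-dimensional flat tori that require distortion $\Omega(\sqrt n)$. Haviv and Regev [HR] proved an upper bound of $O(n\sqrt{\log n})$, and Agarwal, Regev, and Tang [ART] improved it to $O(\sqrt{n\log n})$. These embeddings are built from the underlying lattice.

Eriksson-Bique [E] embedded flat orbifolds, and bounded subsets of manifolds of bounded curvature, with bounds that are at least exponential in $n$. He conjectured that a lower curvature bound alone gives embeddings of bounded sets with uniformly bounded distortion and dimension. Zolotov [Z] proved this. His proof uses the fact that these spaces contain no large sets in which all angles are small, in a suitable rough sense [LOZ]. It is an induction whose every step multiplies the distortion, and it gives no polynomial bound. We are not aware of a published polynomial bound even for smooth manifolds of nonnegative sectional curvature.

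| Spaces | Distortion | Target | Reference |
|---|---|---|---|
| flat tori | $O(\sqrt{n\log n})$ | $\ell_2$ | [ART] |
| flat orbifolds | exponential or larger | finite-dimensional | [E] |
| curvature $\ge0$ | some function of $n$ | finite-dimensional | [Z] |
| curvature $\ge0$ | $O(n\sqrt{\log n})$ | dimension $O(n^2\log^2n)$ | Theorem 1.1 |

The second part of Question 1 does not follow from the first by general dimension reduction, since a doubling subset of $\ell_2$ need not embed into any finite-dimensional space [O].

Our starting point is the theorem of Makarychev and Makarychev [MM] that a union of two Euclidean metric spaces is Euclidean. Their proof has four steps:

1. Take a net whose mesh at $x$ is proportional to a radius $R_x$.
2. Assign a partner to each net point.
3. Extend from the net by the Kirszbraun theorem.
4. Form a direct sum that includes $R_x$ as a coordinate.

Iterating their theorem loses a constant factor each time. Chakarov, Mahabadi, Y. Makarychev, and Vakilian [CMMV] recently reduced the resulting loss to a polynomial for unions of $k$ given Euclidean sets. In our problem no Euclidean pieces are given. We apply the scheme of [MM] $3n$ times, letting the pairs that are still contracted determine the next radius and the next partners. The curvature bound keeps the losses from multiplying.

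### 1.1 Preliminaries

The distortion of an injective map $f$ is $\|f\|_{Lip}\|f^{-1}\|_{Lip}$. We write $s_+=\max(s,0)$. All implied constants are absolute.

Throughout, $(M,d)$ is a complete Alexandrov space of dimension $n\ge2$ and curvature at least $-1$, possibly with boundary (see [BBI]). We use three known facts.

**(F1) Comparison map** [BBI, Proposition 10.6.10]. For every $x\in M$ there is a map $y\mapsto\bar y$ from $M$ to the hyperbolic space $\mathbb H^n$ such that $d(\bar x,\bar y)=d(x,y)$ and $d(\bar y,\bar z)\ge d(y,z)$ for all $y,z$.

**(F2) Kirszbraun theorem** (Lang and Schroeder [LS]). Every $1$-Lipschitz map from a subset of $M$ to $\mathbb H^k$ has a $1$-Lipschitz extension to $M$.

It follows that a $1$-Lipschitz map $f$ from a subset of $M$ to the unit ball of $\mathbb R^k$ has a $2$-Lipschitz extension $M\to\mathbb R^k$. Indeed, $\exp_o(f/2)$ is a $1$-Lipschitz map to $\mathbb H^k$. Extend it and compose with the $2$-Lipschitz map $2\exp_o^{-1}$.

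**(F3) Heat kernel.** With its Hausdorff measure, $M$ is an $\mathrm{RCD}(K,n)$ space for $K=-(n-1)$ [P, ZZ, GKO, AGS14]. Its heat kernel $p_t(x,\cdot)$ is a probability density. The Wasserstein estimate of [EKS] and the log-Harnack inequality of [AGS15] give
$$\int d(x,z)^2p_t(x,z)\,dz\le 2n\,\frac{1-e^{-Kt}}{K},\qquad \mathrm{KL}\big(p_t(x,\cdot)\,\|\,p_t(y,\cdot)\big)\le\frac{K\,d(x,y)^2}{2(e^{2Kt}-1)}.$$
The squared Hellinger distance is at most the Kullback–Leibler divergence. Hence, for $t\le1/n$,
$$\int d(x,z)^2p_t(x,z)\,dz\le4nt,\qquad \big\|\sqrt{p_t(x,\cdot)}-\sqrt{p_t(y,\cdot)}\big\|_{L_2}\le\frac{d(x,y)}{\sqrt t}.\tag{1}$$

We also use the Lovász local lemma. If each of finitely many events has probability at most $p$ and is mutually independent of all but $q$ of the others, and $ep(q+1)\le1$, then with positive probability none of them occurs.

### 1.2 Our Results

**Theorem 1.1.** *Every complete $n$-dimensional Alexandrov space of nonnegative curvature embeds into $\mathbb R^{O(n^2\log^2n)}$ with distortion $O(n\sqrt{\log n})$.*

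The distortion is within a factor $O(\sqrt{n\log n})$ of the best possible (Section 3); we do not close this gap. For curvature at least $-1$, the setting of Eriksson-Bique's conjecture, we prove the following in Section 4.

**Theorem 1.2.** *Let $M$ be a complete $n$-dimensional Alexandrov space of curvature at least $-1$, and let $\Delta\ge1$. Every subset of $M$ of diameter at most $\Delta$ embeds into $\mathbb R^{O(n^2\log^2n+n\Delta)}$ with distortion $O(n\sqrt{\log n}+\Delta\sqrt n)$.*

By Lemma 2.12, it suffices to embed finite subsets. So we fix a finite set $X\subset M$.

## 2. Proof of Theorem 1.1

We begin with an outline. The embedding is built in $3n$ stages. Stage $j$ records the scale of the pairs that are still contracted in a $1$-Lipschitz function $R_j$. It takes a net of mesh proportional to $R_j$ and gives each net point a partner, the far end of a contracted pair nearby. It then adds coordinates that reproduce the distance to the partner at scales well below $R_j$ (Lemmas 2.4 and 2.5).

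These coordinates hardly distinguish a point $x$ from its later partners. So the directions from $x$ to its successive partners form angles that are nearly right or obtuse. This forces the process to stop within $3n$ stages. It also bounds the Lipschitz constant of all the stages together by an absolute constant (Lemma 2.6). The pairs that remain contracted have length within a polynomial factor of some $R_j(x)$, and we separate them with single-scale maps (Lemma 2.10).

Induction on the number of nearly right angles, with a Whitney-type construction at each step, is due to Zolotov [Z]; see also Seo [S]. The main new point is Lemma 2.6, in which the stages incur no cumulative loss.

**Lemma 2.1.**

1. *For every $x\in M$ there are unit vectors $u_x(y)\in\mathbb R^n$, $y\ne x$, such that for all $y,z\ne x$ with $d(x,y)\le2$,*
$$d(y,z)\le d(x,y)-d(x,z)\langle u_x(y),u_x(z)\rangle+\frac{4\,d(x,z)^2}{d(x,y)}.\tag{2}$$
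2. *If $0<s\le\rho$, then an $s$-separated subset of a ball of radius $\rho$ in $M$ has at most $(3e^{2\rho}\rho/s)^n$ points.*

*Proof.* 1. Apply (F1) at $x$, and let $u_x(y)$ be the direction of $\bar y$ from $\bar x$. Put $a=d(x,y)$ and $b=d(x,z)$. If $b\ge a/2$, then $4b^2/a\ge2b$, and (2) follows from the triangle inequality.

Otherwise, let $f(s)$ be the distance from $\bar y$ to the point of the segment $[\bar x,\bar z]$ at distance $s$ from $\bar x$. Then $f\ge a/2$, $f'(0)=-\langle u_x(y),u_x(z)\rangle$, and $f''\le\coth f\le1+2/a\le4/a$. Since $d(y,z)\le f(b)$, Taylor's formula gives (2).

2. Apply (F1) at the center of the ball. The open balls of radius $s/2$ around the images of the points are disjoint and lie in a ball of radius $3\rho/2$. A ball of radius $v$ in $\mathbb H^n$ has volume between $\omega_nv^n$ and $\omega_nv^ne^{nv}$, where $\omega_n$ is the volume of the Euclidean unit ball. Comparing volumes gives the bound. ∎

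The next lemma is a robust form of Rankin's bound [R] on vectors with pairwise non-acute angles. Here $\|P\|_F$ is the Frobenius norm.

**Lemma 2.2.** *Let $u_1,\dots,u_j\in\mathbb R^n$ be unit vectors. Let $P$ be a symmetric matrix with nonnegative entries such that $\langle u_i,u_k\rangle\le P_{ik}$ for $i\ne k$. Then every unit vector $\xi$ satisfies*
$$\sum_i\langle u_i,\xi\rangle_+^2\le1+\|P\|_F,$$
*and $j\le2n(1+\|P\|_F)$.*

*Proof.* Let $\lambda_i=\langle u_i,\xi\rangle_+$. Since $\lambda_i\ge0$,
$$\|\lambda\|^2=\Big\langle\sum_i\lambda_iu_i,\xi\Big\rangle\le\Big\|\sum_i\lambda_iu_i\Big\|\le(1+\|P\|_F)^{1/2}\|\lambda\|.$$
This is the first inequality. Summing it over $\xi=\pm e_1,\dots,\pm e_n$ gives the second. ∎

We now turn to the nets of [MM], with an arbitrary radius function in place of the distance to a set.

**Definition 2.3.** Let $R:X\to[0,1]$ be $1$-Lipschitz, let $U=\{x:R(x)>0\}$, and let $\alpha>0$. A set $A\subset U$ is an *$\alpha$-cover* if

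1. every $x\in U$ has some $a\in A$ with $d(x,a)\le\alpha R(a)$;
2. distinct $a,a'\in A$ satisfy $d(a,a')\ge\alpha\min(R(a),R(a'))$.

As in [MM], a cover is found greedily. Select a remaining point $a$ of $U$ with the least $R(a)$, discard all points within distance $\alpha R(a)$ of it, and repeat.

We attach to a cover a few layers of disjointly supported bump functions. The random shifts are those of Miller, Peng, and Xu [MPX], and the use of the local lemma follows Abraham, Bartal, and Neiman [ABN].

**Lemma 2.4.** *There is $m=O(n\log n)$ with the following property. For $R$ and $U$ as above, there are a set $A\subset U$ and functions $\chi_{l,a}:X\to[0,1]$, for $1\le l\le m$ and $a\in A$, such that:*

1. *$\chi_{l,a}(x)=0$ unless $d(x,a)\le R(a)/10$;*
2. *for every $l$ and $x$, at most one $a$ has $\chi_{l,a}(x)\neq0$;*
3. *for every $x\in U$, at least $m/2$ pairs $(l,a)$ have $\chi_{l,a}(x)=1$;*
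4. *$|\chi_{l,a}(x)-\chi_{l,a}(z)|\le10^5n\,d(x,z)/R(x)$ for all $x\in U$ and $z\in X$.*

*Proof.* Let $\alpha=1/100$ and $\gamma=1/(160n)$, and let $A$ be an $\alpha$-cover. We describe one layer and omit the index $l$; the layers are independent. Let $E_a$, $a\in A$, be independent exponential random variables of rate $4n$. Define
$$S_a(x)=\Big(2+\min(E_a,1)-\frac{d(x,a)}{\alpha R(a)}\Big)_+,\qquad g_a(x)=S_a(x)-\max_{b\ne a}S_b(x),$$
where an empty maximum is $0$. Let $\chi_a=\min(1,(g_a)_+/\gamma)$. The function $S_a$ vanishes at $x$ unless $d(x,a)<3\alpha R(a)$. Items 1 and 2 follow.

Suppose that $x\in U$ and $d(x,z)\le\alpha R(x)$. If $S_b$ is nonzero at $x$ or at $z$, then $R(b)\ge R(x)/2$. Therefore
$$|g_a(x)-g_a(z)|\le400\,d(x,z)/R(x).\tag{3}$$
This proves item 4 for such pairs. For the other pairs, the right-hand side of item 4 exceeds $1$.

It remains to secure item 3. Fix $x\in U$ and let $V(x)=\{a:d(x,a)<3\alpha R(a)\}$. This set is $0.0097R(x)$-separated and lies within distance $0.031R(x)$ of $x$. By Lemma 2.1, $|V(x)|\le16^n$. So some $a\in V(x)$ has $E_a>1$ with probability at most $(16e^{-4})^n\le0.1$.

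Consider the numbers $E_a-d(x,a)/(\alpha R(a))$ for $a\in V(x)$. By memorylessness, the probability that a given $a$ exceeds all the others by $2\gamma$ is at least $e^{-8n\gamma}\ge0.95$ times the probability that $a$ is the largest. The largest number is at least $-1$, because $A$ is a cover. Hence, with probability at least $3/4$, some $a$ has $g_a(x)\ge2\gamma$. Call such a layer *good for $x$*.

Let $A'$ be an $\alpha'$-cover with $\alpha'=\gamma/400$. For $x\in A'$, let $\mathcal E_x$ be the event that fewer than $m/2$ layers are good for $x$. By Hoeffding's inequality, $\Pr(\mathcal E_x)\le e^{-m/8}$.

The event $\mathcal E_x$ depends only on the variables indexed by $V(x)$. The points $x'\in A'$ with $V(x')\cap V(x)\neq\varnothing$ lie within distance $R(x)/2$ of $x$, so they are $(\alpha'R(x)/2)$-separated. By Lemma 2.1, there are $n^{O(n)}$ of them. For a suitable $m=O(n\log n)$, the local lemma gives an outcome in which no $\mathcal E_x$ occurs.

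Finally, every $z\in U$ is within distance $\alpha'R(x)$ of some $x\in A'$. By (3), each layer that is good for $x$ has some $a$ with $g_a(z)\ge\gamma$, that is, $\chi_a(z)=1$. ∎

From now on, we use the parameters
$$\kappa=\frac1{200n},\qquad\varepsilon=\frac{\kappa}{4\cdot10^5n},\qquad\Lambda=\frac4\varepsilon,\qquad\delta=\frac1{100\sqrt n},\qquad\eta=\frac\delta{15}.$$

The next lemma glues the distance functions to the partners. We wind each distance function around a small circle. This keeps its derivative but makes its amplitude so small that the bump functions contribute almost nothing.

**Lemma 2.5.** *Let $R$, $U$, $A$ be as in Lemma 2.4, and let a partner $y_a\in X$ be given for each $a\in A$. There is a map $w:X\to\mathbb R^{2m}$, and for each $x\in U$ a probability measure $\mu_x$ on $\{y_a:d(x,a)\le R(a)/10\}$, with the following properties.*

1. *$\|w(x)\|\le2\varepsilon R(x)$ for all $x\in X$.*
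2. *If $x\in U$ and $t=d(x,z)\le\varepsilon R(x)/2$, then*
$$\Big(\mathbb E_{Y\sim\mu_x}\big(d(z,Y)-d(x,Y)\big)^2\Big)^{1/2}\le2\|w(x)-w(z)\|+2\kappa t.$$
3. *Under the same assumption, $z\in U$ and $\|w(x)-w(z)\|\le I(x,z)+I(z,x)+\kappa t$, where*
$$I(x,z)=\Big(\mathbb E_{Y\sim\mu_x}\big(d(z,Y)-d(x,Y)\big)_+^2\Big)^{1/2}.$$

*Proof.* Let $\tau_a=\varepsilon R(a)$, and define
$$f_a(x)=\tau_a\Big(\cos\frac{d(x,y_a)}{\tau_a},\ \sin\frac{d(x,y_a)}{\tau_a}\Big),\qquad w_l=\sum_a\chi_{l,a}f_a,\qquad w=\frac1{\sqrt m}\bigoplus_{l=1}^mw_l.$$
Let $\mu_x$ be the law of $y_a$ when $(l,a)$ is drawn with probability proportional to $\chi_{l,a}(x)^2$. Note that
$$\frac12\le\frac1m\sum_{l,a}\chi_{l,a}(x)^2\le1\qquad\text{for }x\in U.\tag{4}$$
If $\chi_{l,a}(x)\ne0$, then $0.9R(a)\le R(x)\le1.1R(a)$. This gives item 1.

Now let $t=d(x,z)\le\varepsilon R(x)/2$, and fix $l$. For any numbers $c_a$ between $\chi_{l,a}(x)$ and $\chi_{l,a}(z)$,
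$$\Big\|w_l(x)-w_l(z)-\sum_ac_a\big(f_a(x)-f_a(z)\big)\Big\|\le\sum_a|\chi_{l,a}(x)-\chi_{l,a}(z)|\,\tau_a\le\kappa t.\tag{5}$$
Indeed, the middle sum has at most two nonzero terms. Each of them has $\tau_a\le2\varepsilon R(x)$, and so is at most $2\cdot10^5n\varepsilon t=\kappa t/2$.

Put $D_a=d(z,y_a)-d(x,y_a)$. Then $\|f_a(x)-f_a(z)\|=2\tau_a|\sin(D_a/2\tau_a)|\le|D_a|$. If $\chi_{l,a}(x)\neq0$, then $|D_a|\le t\le\tau_a$, and so $\|f_a(x)-f_a(z)\|\ge0.95|D_a|$.

Take $c_a=\chi_{l,a}(x)$ in (5). At most one $c_a$ is nonzero in each layer. The triangle inequality in $\mathbb R^{2m}$ and (4) give item 2.

Next take $c_a=\min(\chi_{l,a}(x),\chi_{l,a}(z))$. Again at most one $c_a$ is nonzero in each layer, and
$$c_a^2D_a^2\le\chi_{l,a}(x)^2(D_a)_+^2+\chi_{l,a}(z)^2(-D_a)_+^2.$$
Together with (4) and (5), this gives item 3. ∎

We now run the stages.

**Lemma 2.6.** *There are $1$-Lipschitz functions $R_1,\dots,R_{3n}:X\to[0,1]$ and a $15$-Lipschitz map $W:X\to\mathbb R^{6mn}$ with the following property. If $x,z\in X$ and $0<t=d(x,z)\le1$, then either*
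$$\|W(x)-W(z)\|\ge\delta t,$$
*or $\eta t\le R_j(x)\le\Lambda t$ for some $j$.*

*Proof.* Start with $R_0\equiv\Lambda$ and the zero map $W_0$. Suppose that $R_{j-1}$ and $W_{j-1}$ are defined. Call an ordered pair $(b,y)$ of distinct points of $X$ *$j$-bad* if
$$d(b,y)\le R_{j-1}(b)/\Lambda\qquad\text{and}\qquad\|W_{j-1}(b)-W_{j-1}(y)\|\le\delta\,d(b,y).$$
Define
$$R_j(x)=\max_{(b,y)\ j\text{-bad}}\big(\eta\,d(b,y)-d(x,b)\big)_+,$$
with $R_j\equiv0$ if no pair is $j$-bad. This function is $1$-Lipschitz.

If $(b,y)$ is $j$-bad and $d(x,b)\le\eta\,d(b,y)$, then
$$R_{j-1}(x)\ge R_{j-1}(b)-d(x,b)\ge(\Lambda-\eta)\,d(b,y).\tag{6}$$
In particular, $R_j\le R_{j-1}/2$. Also $R_j\le\eta<1$, since bad pairs have length at most $1$.

Apply Lemma 2.4 to $R_j$. For each $a\in A$, choose a $j$-bad pair $(b_a,y_a)$ that attains the maximum defining $R_j(a)$, and let $y_a$ be the partner of $a$. Lemma 2.5 gives a map $w_j$, measures $\mu_{j,x}$, and quantities $I_j(x,z)$. Set $W_j=W_{j-1}\oplus w_j$, and finally $W=W_{3n}$.

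**Claim 2.7.** *Suppose that $W_{j-1}$ is $15$-Lipschitz and $R_j(x)>0$. Every $y$ in the support of $\mu_{j,x}$ satisfies*
$$R_j(x)\le d(x,y)\le2R_{j-1}(x)/\Lambda\le2,\qquad\|W_{j-1}(x)-W_{j-1}(y)\|\le3\delta\,d(x,y).$$

*Proof.* Write $y=y_a$ with $d(x,a)\le R_j(a)/10$, and let $b=b_a$. Then
$$d(x,b)\le d(a,b)+R_j(a)=\eta\,d(b,y).$$
So $(1-\eta)d(b,y)\le d(x,y)\le(1+\eta)d(b,y)$. The upper bound on $d(x,y)$ now follows from (6). The lower bound follows from $R_j(x)\le1.1R_j(a)\le1.1\eta\,d(b,y)$. Finally,
$$\|W_{j-1}(x)-W_{j-1}(y)\|\le(15\eta+\delta)\,d(b,y)=2\delta\,d(b,y)\le3\delta\,d(x,y).\qquad∎$$

**Claim 2.8.** *Suppose that $1\le j\le3n$, that $W_0,\dots,W_{j-1}$ are $15$-Lipschitz, and that $R_j(x)>0$. Draw independent points $Y_i\sim\mu_{i,x}$, $1\le i\le j$, and put $u_i=u_x(Y_i)$. Then $j\le5n/2$, and every unit vector $\xi$ satisfies*
$$\mathbb E\sum_{i\le j}\langle u_i,\xi\rangle_+^2\le\frac54.$$

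*Proof.* For $i<k\le j$, Claim 2.7 gives
$$d(x,Y_k)\le\frac{2R_{k-1}(x)}\Lambda\le\frac{\varepsilon R_i(x)}2\le\frac{\varepsilon\,d(x,Y_i)}2.\tag{7}$$
Define $P_{ii}=0$ and
$$P_{ik}=P_{ki}=\frac{|d(Y_k,Y_i)-d(x,Y_i)|}{d(x,Y_k)}+2\varepsilon\qquad(i<k).$$
By (7) and by (2) with $y=Y_i$ and $z=Y_k$, we have $\langle u_i,u_k\rangle\le P_{ik}$.

Condition on $Y_k=z$, and let $t=d(x,z)$. By (7), item 2 of Lemma 2.5 applies to $w_i$ for each $i<k$. Since $2\varepsilon\le\kappa$, it gives
$$\big(\mathbb E[P_{ik}^2\mid Y_k=z]\big)^{1/2}\le\frac{2\|w_i(x)-w_i(z)\|}{t}+3\kappa.$$
By Claim 2.7,
$$\sum_{i<k}\|w_i(x)-w_i(z)\|^2=\|W_{k-1}(x)-W_{k-1}(z)\|^2\le(3\delta t)^2.$$
Therefore
$$\Big(\sum_{i<k}\mathbb E[P_{ik}^2\mid Y_k=z]\Big)^{1/2}\le6\delta+3\kappa\sqrt{3n}\le\frac1{10\sqrt n}.$$
Summing over $k$, we get $\mathbb E\|P\|_F^2\le2\cdot3n/(100n)=0.06$. Hence $\mathbb E\|P\|_F\le1/4$. Both assertions follow by taking expectations in Lemma 2.2. ∎

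**Claim 2.9.** *The map $W_j$ is $15$-Lipschitz for every $j\le3n$.*

*Proof.* We use induction on $j$. Fix $x\ne z$, and let $t=d(x,z)$. The indices $i\in\{1,\dots,j\}$ with
$$t\le\varepsilon\min(R_i(x),R_i(z))/2$$
form an initial segment $\{1,\dots,k\}$, possibly empty.

For $i\le k$ and $Y_i\sim\mu_{i,x}$, inequality (2) and Claim 2.7 give
$$d(z,Y_i)-d(x,Y_i)\le t\,\langle u_x(Y_i),-u_x(z)\rangle_++2\varepsilon t.$$
By Claim 2.8, applied with $k$ in place of $j$,
$$\Big(\sum_{i\le k}I_i(x,z)^2\Big)^{1/2}\le\big(\sqrt{5/4}+2\varepsilon\sqrt{3n}\big)t\le1.2\,t.$$
The same holds with $x$ and $z$ exchanged. By item 3 of Lemma 2.5,
$$\|W_k(x)-W_k(z)\|\le2.4\,t+\kappa\sqrt{3n}\,t\le3t.$$

If $k<j$, then $R_{k+1}(x)+R_{k+1}(z)\le4t/\varepsilon+t\le5t/\varepsilon$, and this sum at least halves at each later stage. By item 1 of Lemma 2.5,
$$\sum_{k<i\le j}\|w_i(x)-w_i(z)\|^2\le(10t)^2\Big(1+\frac14+\frac1{16}+\cdots\Big)\le(12t)^2.$$
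Thus $\|W_j(x)-W_j(z)\|\le15t$. ∎

We now finish the proof of Lemma 2.6. Claims 2.8 and 2.9 imply that $R_{3n}\equiv0$. Let $0<t=d(x,z)\le1$, so that $t\le R_0(x)/\Lambda$. There is then a $j\in\{1,\dots,3n\}$ with
$$R_j(x)/\Lambda<t\le R_{j-1}(x)/\Lambda.$$
If $(x,z)$ is not $j$-bad, then $\|W(x)-W(z)\|\ge\|W_{j-1}(x)-W_{j-1}(z)\|>\delta t$. If it is $j$-bad, then $R_j(x)\ge\eta t$ by the definition of $R_j$. ∎

It remains to separate pairs at a prescribed scale. Heat kernel embeddings go back to Bérard, Besson, and Gallot [BBG]. Projecting a net and then extending by the Kirszbraun theorem is the method of Gottlieb and Krauthgamer [GK].

**Lemma 2.10.** *Let $0<r\le1$, $\rho\ge r$, and $\sigma=r/(40\sqrt n)$. There is an $8$-Lipschitz map $\psi:X\to\mathbb R^k$, with $k=O(n\rho+n\log(n\rho/r))$, such that $\|\psi(x)\|\le3\sigma$ for all $x$, and*
$$\|\psi(x)-\psi(y)\|\ge\sigma/3\qquad\text{whenever }r\le d(x,y)\le\rho.$$

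*Proof.* Let $\zeta$ equal $1$ on $[0,r/6]$, equal $0$ on $[r/3,\infty)$, and be linear in between. Define $H:X\to L_2(M)$ by
$$H(x)(z)=\sigma\,\zeta(d(x,z))\sqrt{p_{\sigma^2}(x,z)}.$$
By (1), $H$ is Lipschitz with constant $1+6\sigma/r\le2$. By (1) and Markov's inequality, $0.91\sigma^2\le\|H(x)\|^2\le\sigma^2$. If $d(x,y)\ge2r/3$, then $H(x)$ and $H(y)$ are orthogonal, and so $\|H(x)-H(y)\|\ge\sigma$.

Let $N$ be a maximal $(\sigma/100)$-separated subset of $X$. Let $\xi_1,\dots,\xi_k$ be independent Gaussian white noises on $M$, and put $\Pi f=k^{-1/2}(\xi_1(f),\dots,\xi_k(f))$. For a fixed $f\in L_2(M)$, the inequalities
$$\|f\|/2\le\|\Pi f\|\le2\|f\|$$
fail with probability at most $2e^{-ck}$, for an absolute constant $c>0$.

For $x\in N$, let $\mathcal E_x$ be the event that they fail for $f=H(x)$, or for $f=H(x)-H(y)$ with some $y\in N$ within distance $2\rho$ of $x$. This event depends only on the noises in the ball of radius $3\rho$ around $x$. By Lemma 2.1, a ball of radius $6\rho$ contains at most $q$ points of $N$, where $\log q=O(n\rho+n\log(n\rho/r))$. Thus $\mathcal E_x$ has probability at most $2(q+1)e^{-ck}$ and is mutually independent of all but $q$ of the other events. For a suitable $k=O(\log q)$, the local lemma gives a $\Pi$ for which no $\mathcal E_x$ occurs.

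On $N$, the map $\Pi H$ has norm at most $2\sigma$. It is also $4$-Lipschitz there; for pairs at distance more than $2\rho$, this follows from the bound on the norm. By (F2), applied to $\Pi H/4$, it extends to an $8$-Lipschitz map $\psi$ on $X$.

Every point of $X$ is within $\sigma/100$ of $N$, so $\|\psi\|\le3\sigma$. If $r\le d(x,y)\le\rho$, then the net points nearest to $x$ and $y$ are at a distance between $2r/3$ and $2\rho$. Hence
$$\|\psi(x)-\psi(y)\|\ge\frac\sigma2-\frac{16\sigma}{100}\ge\frac\sigma3.\qquad∎$$

We can now assemble the embedding.

**Theorem 2.11 (Theorem 1.1, local form).** *Let $X$ be a finite subset of a complete $n$-dimensional Alexandrov space of curvature at least $-1$. There is a map $\Phi:X\to\mathbb R^{O(n^2\log^2n)}$ with $\|\Phi\|_{Lip}=O(\sqrt{n\log n})$ such that*
$$\|\Phi(x)-\Phi(z)\|\ge\frac{d(x,z)}{3000\sqrt n}\qquad\text{whenever }d(x,z)\le1.$$

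*Proof.* Take $W$ and $R_1,\dots,R_{3n}$ from Lemma 2.6. For $i\ge0$, let $r_i=2^{-i}$, and let $\psi_i$ be the map of Lemma 2.10 for $r=r_i$ and $\rho=2r_i$. We may take all the $\psi_i$ to have values in the same space $\mathbb R^k$, with $k=O(n\log n)$.

Let $\theta$ equal $1$ on $[\eta/2,4\Lambda]$, vanish outside $(\eta/4,8\Lambda)$, and be linear on the two intervals in between. Put
$$\psi_{j,i}(x)=\theta\big(R_j(x)/r_i\big)\,\psi_i(x).$$
The Lipschitz constant of $\psi_{j,i}$ is at most
$$8+\frac4{\eta r_i}\cdot\frac{3r_i}{40\sqrt n}=458.$$

Let $Q=\lceil\log_2(32\Lambda/\eta)\rceil=O(\log n)$. For $0\le s<Q$, define
$$\Psi_{j,s}=\sum_{i\equiv s\ (\mathrm{mod}\ Q)}\psi_{j,i}.$$
At each point, at most one term of this sum has a nonzero factor $\theta$. So $\Psi_{j,s}$ is $916$-Lipschitz. The embedding is
$$\Phi=W\oplus\bigoplus_{j=1}^{3n}\Big(R_j\oplus\bigoplus_{s=0}^{Q-1}\Psi_{j,s}\Big).$$
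Its Lipschitz constant is $O(\sqrt{nQ})=O(\sqrt{n\log n})$. Its dimension is $6mn+3n(1+Qk)=O(n^2\log^2n)$.

Let $0<t=d(x,z)\le1$. If $\|W(x)-W(z)\|\ge\delta t$, we are done. Otherwise, Lemma 2.6 gives a $j$ with $\eta t\le R_j(x)\le\Lambda t$. There are two cases.

Suppose first that $R_j(z)\le R_j(x)/2$. Then the coordinate $R_j$ contributes at least $\eta t/2=t/(3000\sqrt n)$.

Suppose now that $R_j(z)>R_j(x)/2$. Choose $i$ with $r_i\le t<2r_i$. Both $R_j(x)$ and $R_j(z)$ lie in
$$[\eta t/2,(\Lambda+1)t]\subset[\eta r_i/2,4\Lambda r_i].$$
Hence, for $s\equiv i\pmod Q$, the map $\Psi_{j,s}$ agrees with $\psi_i$ at both $x$ and $z$. It contributes at least $r_i/(120\sqrt n)\ge t/(240\sqrt n)$. ∎

If $M$ has nonnegative curvature, rescale its metric so that the finite set $X$ has diameter at most $1$. The curvature remains nonnegative, and Theorem 2.11 embeds $X$ with distortion $O(n\sqrt{\log n})$. Theorem 1.1 now follows from the lemma below.

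### 2.1 Compactness argument

Finite-dimensional Alexandrov spaces are separable, so the following standard lemma applies to their subsets (compare [MM]).

**Lemma 2.12.** *If every finite subset of a separable metric space $Z$ embeds into $\mathbb R^k$ with distortion at most $D$, then so does $Z$.*

*Proof.* Let $x_1,x_2,\dots$ be dense in $Z$. For each $i$, embed $\{x_1,\dots,x_i\}$ by a non-contracting $D$-Lipschitz map $f_i$ with $f_i(x_1)=0$. For every $j$, the sequence $f_i(x_j)$ is bounded in $\mathbb R^k$. So a diagonal subsequence converges at every $x_j$. The limit is non-contracting and $D$-Lipschitz, and it extends to $Z$ by continuity. ∎

## 3. Lower bounds on distortion

Known examples show how much room is left in Theorems 1.1 and 1.2.

Khot and Naor [KN] construct flat tori of dimension $n$ whose embeddings into $\ell_2$ all have distortion $\Omega(\sqrt n)$. Thus the worst distortion of an $n$-dimensional space of nonnegative curvature lies between $\Omega(\sqrt n)$ and $O(n\sqrt{\log n})$. The target dimension must be at least $n$, as $M=\mathbb R^n$ shows.

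The linear dependence on $\Delta$ in Theorem 1.2 is necessary already for $n=2$. Take a $3$-regular expander on $k$ vertices. Replace each vertex by a hyperbolic pair of pants with boundary lengths $1$, and glue the pants along the edges. The resulting surface has curvature $-1$ and diameter $\Delta=\Theta(\log k)$. It contains a copy of the vertex set with distortion $O(1)$. By [LLR], every embedding of it into $\ell_2$ has distortion $\Omega(\log k)=\Omega(\Delta)$.

## 4. Corollaries and extensions to Theorem 1.1

### 4.1 Curvature bounded below

*Proof of Theorem 1.2.* By Lemma 2.12, we may assume that the subset $X$ is finite. Take $\Phi$ from Theorem 2.11. Take $\psi$ from Lemma 2.10 with $r=1$ and $\rho=\Delta$; its dimension is $O(n\Delta+n\log n)$.

The map $\Phi\oplus\Delta\psi$ has Lipschitz constant $O(\sqrt{n\log n}+\Delta)$. If $d(x,z)\le1$, then $\Phi$ contracts this distance by a factor of at most $3000\sqrt n$. If $1\le d(x,z)\le\Delta$, then
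$$\Delta\|\psi(x)-\psi(z)\|\ge\frac{\Delta}{120\sqrt n}\ge\frac{d(x,z)}{120\sqrt n}.$$
The bounds on the distortion and the dimension follow. ∎

### 4.2 Manifolds, convex hypersurfaces, and quotients

**Corollary 4.1.** *Each of the following spaces embeds into $\mathbb R^{O(n^2\log^2n)}$ with distortion $O(n\sqrt{\log n})$:*

1. *a complete connected Riemannian $n$-manifold of nonnegative sectional curvature;*
2. *the boundary of a convex body in $\mathbb R^{n+1}$, with its intrinsic metric;*
3. *the quotient of a space in item 1 or 2 by a closed group of isometries.*

*Proof.* These are Alexandrov spaces of nonnegative curvature and dimension at most $n$ [BBI, Chapter 10]. Multiply by a Euclidean factor to make the dimension exactly $n$, and apply Theorem 1.1. ∎

## 5. Open problems

**Question 2.** *Does every $n$-dimensional Alexandrov space of nonnegative curvature embed into $\ell_2$ with distortion $n^{1/2+o(1)}$?*

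The map $W$ of Lemma 2.6 already achieves the ratio $O(\sqrt n)$ on the pairs that it separates. The remaining loss comes from the $O(n\log n)$ maps $R_j$ and $\Psi_{j,s}$, whose Lipschitz constants we bound separately.

**Question 3.** *Can the target dimension in Theorem 1.1 be reduced to $n^{1+o(1)}$ while the distortion remains polynomial?*

**Question 4.** *Is there a similar polynomial bound for reversible Finsler manifolds whose distance satisfies Busemann's concavity condition?*

Our proof uses the Euclidean inner product in (2), and the Hilbertian structure behind (F2) and (F3).
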